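\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\vec{\bf 1}}
\newcommand{\Rm}{\mathit{Rm}}
\newcommand{\Ric}{\mathit{Ric}}
\newcommand{\Sec}{\mathit{Sec}}

\begin{document}

\title[Almost negative curvature on arbitrary manifolds]
{Almost negative curvature and existence theorems for prescribed curvature problems on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\varepsilon>0$, every manifold of dimension $n\geq3$, closed or not, carries a complete metric of negative Ricci curvature whose sectional curvatures are pointwise less than $\varepsilon$ times the absolute value of the scalar curvature. This strengthens Lohkamp's theorem and is false for $\varepsilon=0$. In dimension three we determine all convex conditions of negative curvature that can be met on every manifold. In dimension four we find the optimal form of the theorem for the modified Schouten tensors, and show that $S^4$ has a metric with negative definite Schouten tensor. As an application, a large class of fully nonlinear prescribed curvature problems has complete solutions on every manifold, for every positive prescribed function.
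\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the theory of fully nonlinear curvature equations is to decide which manifolds carry a complete metric with a prescribed curvature function. For equations of negative type, the existence theorems start from a metric that is already admissible. This is so in the work of Gursky-Viaclovsky \cite{GV} on closed manifolds and of Yuan \cite{Yuan21} on complete noncompact manifolds. For instance, \cite[Theorem 1.2]{Yuan21} prescribes the $\sigma_k$ curvature of the Einstein tensor on manifolds of negative sectional curvature. One would like to know whether hypotheses of this kind restrict the manifold at all.

Two cases are classical. Negative sectional curvature is very restrictive, by the Cartan-Hadamard theorem. Negative Ricci curvature is no restriction, by the theorems of Gao-Yau \cite{GY} for closed $3$-manifolds (see also Brooks \cite{Brooks}) and of Lohkamp \cite{Lohkamp} in general. Between the two, Gursky-Streets-Warren \cite{GSW} proved that the interior of a compact $3$-manifold with boundary has complete conformal metrics that are almost negatively curved, in the sense that $\Sec<\varepsilon|R|$. More recent work on admissible metrics in a conformal class, on manifolds with boundary, can be found in \cite{DN,FG,Yuan23}. Conformal deformation alone cannot settle the question on closed manifolds, nor produce arbitrarily large negative curvature on complete ones.

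In this paper we show that the topological restrictions disappear as soon as negative sectional curvature is relaxed by an arbitrarily small relative amount.

Manifolds are smooth, connected, without boundary and of dimension $n\geq3$, unless stated otherwise. We write $\Rm_g$, $\Sec_g$, $\Ric_g$ and $R_g$ for the curvature operator and the sectional, Ricci and scalar curvatures. The Schouten and Einstein tensors are
\[
A_g=\frac{1}{n-2}\Big(\Ric_g-\frac{R_g}{2(n-1)}g\Big),\qquad G_g=\Ric_g-\frac{R_g}{2}g .
\]
We begin with two special cases of our results.

\begin{theorem}\label{thm-sec}
For every $\varepsilon>0$, every manifold of dimension $n\geq3$ admits a complete metric $g$ with
\[
\Ric_g<0\quad\mbox{and}\quad \Sec_g<\varepsilon|R_g|
\]
at each point. In fact all eigenvalues of $\Rm_g$ are less than $\varepsilon|R_g|$.
\end{theorem}

\begin{theorem}\label{thm-low}
If $n=3$ or $4$, the metric in Theorem \ref{thm-sec} can be chosen to satisfy also $A_g<\varepsilon|R_g|g$. Moreover, the standard smooth $4$-sphere admits a metric with $A_g<0$.
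\end{theorem}

One cannot take $\varepsilon=0$ in either theorem. For the first this follows from the Cartan-Hadamard theorem. For the second, $A_g<0$ implies $\Sec_g<0$ if $n=3$, and it forces a closed manifold to have positive Euler characteristic if $n=4$, by the Chern-Gauss-Bonnet formula.

To state the general results, let $\cA_n$ be the space of algebraic curvature operators on $\Lambda^2\R^n$, normalized so that the identity $I$ belongs to the unit sphere.

\begin{definition}
A \emph{curvature cone} is a nonempty, open, convex, $O(n)$-invariant cone $\cC\subset\cA_n$ on which the scalar curvature is negative. For $3\leq k\leq n$, we let $T_k\in\cA_n$ be the operator equal to $-1$ on $e_1\wedge e_2,\dots,e_1\wedge e_k$ and to $0$ on the other $e_i\wedge e_j$.
\end{definition}

Our main result says that one test operator suffices.

\begin{theorem}\label{thm-main}
Let $\cC\subset\cA_n$ be a curvature cone containing $T_3$. There is a constant $\Lambda=\Lambda(\cC)$ such that for every Riemannian $n$-manifold $(M,g)$ and every positive continuous function $\Theta$ on $M$, there is a smooth metric $\tilde g$ with
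\begin{equation}\label{main-concl}
\Rm_{\tilde g}\in\cC,\qquad \Ric_{\tilde g}<-\Theta\tilde g,\qquad \Lambda^{-1}g\leq\tilde g\leq\Lambda g\quad\mbox{in }M .
\end{equation}
In particular, $\tilde g$ is complete if $g$ is.
\end{theorem}

In dimension three the hypothesis is also necessary, which gives a complete classification.

\begin{theorem}\label{thm-3d}
For a curvature cone $\cC\subset\cA_3$, exactly one of the following holds.
\begin{enumerate}
\item $T_3\in\cC$, and every $3$-manifold admits a complete metric with $\Rm\in\cC$.
\item Every element of $\cC$ has negative sectional curvature, and a closed orientable $3$-manifold admits a metric with $\Rm\in\cC$ if and only if it is hyperbolic.
\end{enumerate}
\end{theorem}

We now turn to the prescribed curvature equation
\begin{equation}\label{main-equ}
f(\lambda(-g^{-1}A_g))=\psi,\qquad\lambda(-g^{-1}A_g)\in\Gamma\quad\mbox{in }M,
\end{equation}
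where $\lambda(\cdot)$ denotes the eigenvalues. Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}\subset\R^n$. As in \cite{CNS,Yuan21}, $\Gamma$ is an open symmetric convex cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$, and $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ satisfies
\begin{equation}\label{structure}
\begin{aligned}
&f\mbox{ is symmetric, concave and homogeneous of degree one},\\
&f>0\mbox{ and }\partial f/\partial\lambda_i>0\mbox{ in }\Gamma,\qquad f=0\mbox{ on }\partial\Gamma .
\end{aligned}
\end{equation}
The cone is of \emph{type 2} if $(1,0,\dots,0)\in\Gamma$. This is the case in which $f$ is uniformly elliptic, see \cite[Section 6]{Yuan21}. Put
\[
\lambda^*=(2n-4,\,n-3,\,n-3,\,-2,\dots,-2)\in\R^n .
\]

\begin{theorem}\label{thm-prescribed}
Assume \eqref{structure}. Suppose that $n\in\{3,4\}$ and $\Gamma$ is of type 2, or that $n\geq5$ and $\lambda^*\in\Gamma$. Then for every $n$-manifold $M$ and every $0<\psi\in C^\infty(M)$, there is a smooth complete metric solving \eqref{main-equ}. For $n=3$ this conclusion holds only if $\Gamma$ is of type 2.
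\end{theorem}

No curvature hypothesis and no bound on $\psi$ is needed. We record two consequences.

\begin{corollary}\label{coro-einstein}
Let $1\leq k\leq n-1$. Every positive smooth function on any $n$-manifold equals $\sigma_k(\lambda(g^{-1}G_g))$ for some complete metric $g$ with $\lambda(g^{-1}G_g)\in\Gamma_k$. This fails for $k=n=3$.
\end{corollary}

\begin{corollary}\label{coro-tau}
Let $n\in\{3,4\}$ and $A^\tau_g=\frac1{n-2}\big(\Ric_g-\frac{\tau R_g}{2(n-1)}g\big)$. If $\tau<1$, then every positive smooth function on any $n$-manifold equals $\det(-g^{-1}A^\tau_g)$ for some complete metric with $A^\tau_g<0$. This fails for $\tau=1$.
\end{corollary}

\begin{remark}
For $n\geq4$ we do not claim that the hypothesis $T_3\in\cC$ is necessary, and for $n\geq5$ our argument does not reach all cones of type 2. The pinching in Theorem \ref{thm-sec} is pointwise. It differs from the condition $\Sec\cdot\mathrm{diam}^2<\varepsilon$ studied in dimension three by Gromov, Buser-Gromoll and Bavard \cite{Gromov,BG,Bavard}, which we do not address.
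\end{remark}

A key ingredient is a Dehn filling theorem with no condition on the length of the slope (Theorem \ref{thm-filling}). Filling cusps by torus-invariant metrics goes back to the $2\pi$ theorem of Gromov and Thurston \cite{BH} and to Anderson \cite{Anderson}, where the slopes must be long. Concentrating the construction near a link is also the idea of \cite{GY,Brooks}. The new point is a scale-invariant model, whose curvature in dimension three is arbitrarily close to the ray through $T_3$, along which the cone angle decreases by any desired factor. This produces the required metrics on $S^3$ and $S^4$. A conformally flat neck, which smooths a corner of the kind found by Li-Nguyen \cite{LN} on annuli, turns them into compactly supported deformations of Euclidean space. From there we follow the scheme of Lohkamp \cite{Lohkamp}: induction on the dimension, and then insertion of many small copies into $M$, combined with local conformal deformations as in Ehrlich \cite{Ehrlich}. We give all the details, since general curvature cones are not treated in those papers.

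The paper is organized as follows. Section \ref{sec-prelim} contains notation, a conformal barrier and the results we quote. Section \ref{sec-filling} proves the Dehn filling theorem. Section \ref{sec-seed} constructs the deformations of Euclidean space. In Section \ref{sec-proof} we prove Theorems \ref{thm-sec}, \ref{thm-low}, \ref{thm-main} and \ref{thm-3d}. Section \ref{sec-prescribed} treats equation \eqref{main-equ}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}

We write $g_0$ for the Euclidean metric, $B_r$ for the open Euclidean ball about the origin, and $\one=(1,\dots,1)$. The quantities $R(T)$, $\Ric(T)$ and $A(T)$ depend linearly on $T\in\cA_n$. For $T\in\cA_k$ with $k<n$, the extension of $T$ by zero is denoted by $T\oplus0$; it is the curvature operator of a product with a flat factor. For a symmetric endomorphism $B$ we set
\[
(B\wedge g)(X\wedge Y)=BX\wedge Y+X\wedge BY .
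\]
Thus $T_n=-(e_1\otimes e_1)\wedge g$.

Let $\cC\subset\cA_n$ be a curvature cone. Averaging over $O(n)$ shows that $-I\in\cC$. Since $(k-2)T_k$ is a sum of $O(n)$-conjugates of $T_3$,
\begin{equation}\label{T3Tk}
T_3\in\cC\quad\Longrightarrow\quad T_k\in\cC\ \mbox{ for }3\leq k\leq n .
\end{equation}
Similarly, if $T_n\in\cC$, then $-B\wedge g\in\cC$ for all nonzero $B\geq0$.

We measure membership in $\cC$ by
\[
m(T)=m_{\cC}(T)=\sup\{t\in\R:\ T+tI\in\overline{\cC}\}.
\]
This function is finite, $O(n)$-invariant, concave and positively homogeneous. Hence it is Lipschitz, and
\[
m(T+T')\geq m(T)+m(T'),\qquad\cC=\{m>0\},\qquad\overline{\cC}=\{m\geq0\}.
\]

\subsection{Conformal change and a barrier}

For $\tilde g=e^{2u}g$, in corresponding orthonormal frames,
\begin{equation}\label{conformal}
e^{2u}\Rm_{\tilde g}=\Rm_g-\Big(\nabla^2u-du\otimes du+\frac12|du|^2g\Big)\wedge g .
\end{equation}
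Given $N>0$, let $\chi(t)=e^{-N/t}$ for $t>0$ and $\chi(t)=0$ for $t\leq0$.

\begin{lemma}\label{lem-barrier}
Let $T_n\in\cC$ and $a\geq1$. There are positive constants $N,c,\delta_0$, depending only on $\cC$ and $a$, such that $0<\chi+\chi'\leq\chi''$ on $(0,a]$ and the following holds. Let $\varphi$ be a smooth function on a Riemannian $n$-manifold and $w=\chi(\varphi)$. At every point where
\begin{equation}\label{phi-cond}
0<\varphi\leq a,\qquad a^{-1}\leq|d\varphi|\leq a,\qquad|\nabla^2\varphi|\leq a,
\end{equation}
we have, for $0<\delta\leq\delta_0$,
\begin{align}
m(-\nabla^2w\wedge g)&\geq2c\,\chi''(\varphi),\label{barrier-lin}\\
m\big(e^{2\delta w}\Rm_{e^{2\delta w}g}\big)&\geq m(\Rm_g)+c\,\delta\chi''(\varphi).\label{barrier}
\end{align}
\end{lemma}

\begin{proof}
We have $\chi=t^2\chi'/N$ and $\chi'=t^2\chi''/(N-2t)$. So $\chi/\chi''$ and $\chi'/\chi''$ are positive and tend to zero uniformly on $(0,a]$ as $N\to\infty$. Since $\nabla^2w=\chi''d\varphi\otimes d\varphi+\chi'\nabla^2\varphi$,
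\[
m(-\nabla^2w\wedge g)\geq a^{-2}m(T_n)\chi''-Ca\chi' .
\]
For large $N$ this gives \eqref{barrier-lin} with $c=m(T_n)/(4a^2)$. With $N$ fixed, $|dw|^2\leq a^2(\chi')^2\leq C\chi''$. Thus the quadratic terms in \eqref{conformal} for $u=\delta w$ are $O(\delta^2\chi'')$, and \eqref{barrier} follows.
\end{proof}

\subsection{Hyperbolic link complements}

Let $X$ be a complete noncompact hyperbolic $n$-manifold of finite volume whose cusps are \emph{toral}, that is, of the form
\[
\big((-\infty,0]\times\R^{n-1}/L,\ dr^2+e^{2r}g_0\big)
\]
for lattices $L$. Choose a primitive vector $\mu\in L$ for each cusp. The corresponding \emph{Dehn filling} is the closed manifold obtained by replacing each cusp with $D^2\times T^{n-2}$, glued linearly so that $\mu$ bounds a disc. For $n=3,4$ linearity is no restriction, because diffeomorphisms of $T^2$ and $T^3$ are isotopic to linear ones.

\begin{theorem}[\cite{Riley,Iv1,Iv2}]\label{thm-links}
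For $n=3$ and $n=4$, the standard smooth sphere $S^n$ is a Dehn filling of a finite-volume hyperbolic $n$-manifold with toral cusps.
\end{theorem}

For $n=3$ one takes the figure-eight knot complement \cite{Riley}. For $n=4$ one takes Ivan\v si\'c's complement of five tori \cite{Iv1}, whose ambient sphere is shown to be standard in \cite{Iv2}. The case $n=4$ is used only for the improvements special to dimension four, and not for Theorems \ref{thm-sec} and \ref{thm-main}.

\subsection{Existence in a conformal class}

The following is the case $\alpha=-1$ of Theorems 1.5 and 3.1 in \cite{Yuan21}. It is used only in Section \ref{sec-prescribed}.

\begin{theorem}[\cite{Yuan21}]\label{thm-yuan}
Assume \eqref{structure}, $\tau<1$ and $0<\psi\in C^\infty(M)$, and consider
\begin{equation}\label{equ-tau}
f(\lambda(-\hat g^{-1}A^\tau_{\hat g}))=\psi,\qquad\lambda(-\hat g^{-1}A^\tau_{\hat g})\in\Gamma,\qquad\hat g=e^{2u}g .
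\end{equation}
Smooth solutions satisfy interior $C^2$ estimates in terms of $\sup|u|$ and the data. If $(M,g)$ is complete and noncompact, $\lambda(-g^{-1}A^\tau_g)\in\Gamma$ and $f(\lambda(-g^{-1}A^\tau_g))\geq\psi$, then \eqref{equ-tau} has a smooth complete solution.
\end{theorem}

\section{Dehn filling along arbitrary slopes}\label{sec-filling}

\subsection{Torus-invariant metrics}

Consider
\begin{equation}\label{warped}
g=dr^2+\sum_{i=1}^{n-1}a_i(r)^2dy_i^2,
\end{equation}
with orthonormal frame $e_0=\partial_r$, $e_i=a_i^{-1}\partial_{y_i}$. The curvature operator is diagonal in the basis $e_i\wedge e_j$, $0\leq i<j\leq n-1$. We describe such an operator by the numbers $k_{ij}$ which are \emph{minus} its eigenvalues. For \eqref{warped} these are $k_{0i}=a_i''/a_i$ and $k_{ij}=a_i'a_j'/(a_ia_j)$, where $i,j\geq1$. In terms of $s=\log r$ and the exponents $x_i=ra_i'/a_i$,
\begin{equation}\label{exponents}
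r^2k_{0i}=\frac{dx_i}{ds}+x_i(x_i-1),\qquad r^2k_{ij}=x_ix_j .
\end{equation}

Fix $b=(1,b_2,\dots,b_{n-1})\in\R^{n-1}$. We define diagonal operators $P(x)$, for $x\in\R^{n-1}$, and $P'$, $Q$ by
\[
\begin{array}{lll}
P(x):&k_{0i}=x_i(x_i-1),\quad k_{ij}=x_ix_j&(i,j\geq1),\\[1mm]
P':&k_{0i}=2b_i-1,\quad k_{ij}=b_i+b_j&(i,j\geq1),\\[1mm]
Q:&k_{01}=0,\quad k_{0i}=k_{1i}=b_i,\quad k_{ij}=0&(i,j\geq2).
\end{array}
\]
Then
\begin{equation}\label{ray}
P(b+t\one)=P(b)+tP'-t^2I .
\end{equation}

\begin{lemma}\label{lem-torus}
Let $\cC$ be a curvature cone containing $Q$, $P(b)$ and $P'$. For every $\ell>0$ there are $\bar r>0$ and a metric \eqref{warped} on $0<r\leq\bar r$ such that:
\begin{enumerate}
\item near $r=0$, $a_1=r$ and $a_2,\dots,a_{n-1}$ are positive smooth functions of $r^2$;
\item near $r=\bar r$, $a_1=\frac{\ell}{2\pi}e^{r-\bar r}$ and $a_i=e^{r-\bar r}$ for $i\geq2$;
\item $\Rm_g\in\cC$, including at the axis $r=0$.
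\end{enumerate}
\end{lemma}

\begin{proof}
The set $E=\{x:P(x)\in\cC\}$ is open and contains $b$.

\emph{Step 1. The core.} Start with $a_1=r$ and $a_i=(1+r^2)^{b_i/2}$ for $i\geq2$. With $\theta=r^2/(1+r^2)$ we have $x_1=1$, $x_i=b_i\theta$ and $d\theta/ds=2\theta(1-\theta)$. By \eqref{exponents},
\[
(1+r^2)\Rm_g=(1-\theta)Q+\theta P(b)\in\cC\qquad\mbox{for all }r\geq0 .
\]
As $s\to\infty$, $x\to b$ and $dx/ds\to0$. So we may cut off $x-b$ on a distant unit interval of $s$, keeping $\Rm_g\in\cC$. After this interval $x=b$. From now on we prescribe $x(s)$ and recover the $a_i$ by integration.

\emph{Step 2. Reducing the cone angle.} Choose $\alpha<1$ so close to $1$ that the segment from $b$ to $b^-=(\alpha,b_2,\dots,b_{n-1})$ lies in $E$. By \eqref{ray}, $b+t\one\in E$ for all $t\geq0$. Fix $t_0$ so large that $\cC$ contains all diagonal operators with $|k_{ij}-1|\leq1/t_0$, and the segment from $b+t_0\one$ to $t_0\one$ lies in $E$. This is possible because $t^{-2}P(t\one+\xi)\to-I$ as $t\to\infty$, uniformly for bounded $\xi$.

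The polygonal path
\[
b\ \to\ b^-\ \to\ b\ \to\ b+t_0\one\ \to\ t_0\one
\]
is a compact subset of $E$. By \eqref{exponents}, $\Rm_g\in\cC$ as long as $x(s)$ runs along it slowly enough. Fix such a smooth parametrization, constant near the vertices, and then insert an additional pause of length $S$ at $b^-$. Let $r_*$ be the value of $r$ at the end of the path. Since $\frac{d}{ds}\log(a_1/r)=x_1-1$,
\begin{equation}\label{gain}
a_1(r_*)/r_*=C_1e^{-(1-\alpha)S},
\end{equation}
where $C_1$ does not depend on $S$.

\emph{Step 3. The cusp.} Fix a smooth function $\zeta$ on $[1,\infty)$ with $\zeta(t)=t/t_0$ near $1$, $0\leq\zeta'\leq1/t_0$, and $\zeta$ constant on $[2,\infty)$. For $r\geq r_*$, put $z(r)=r_*\zeta(r/r_*)$ and $a_i'/a_i=1/z$ for all $i$. This continues the metric smoothly. We have $z^2k_{0i}=1-z'$ and $z^2k_{ij}=1$, so $\Rm_g\in\cC$. For $r\geq2r_*$ the metric has constant negative curvature, and by \eqref{gain},
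\[
a_1'(2r_*)=C_2e^{-(1-\alpha)S}
\]
with $C_2$ independent of $S$. Choose $S$ so that this number is less than $\ell/2\pi$.

Multiply the metric by a constant so that the constant curvature becomes $-1$. This multiplies $r$ and the $a_i$ by the same factor, so it preserves (1) and the values of $a_1'$. In the region of constant curvature we now have $a_i'=a_i$. Hence $a_1$ starts there below $\ell/2\pi$, and it reaches $\ell/2\pi$ at some later $\bar r$. Finally, multiplying $a_2,\dots,a_{n-1}$ by constants does not change the curvature, so we can arrange (2).
\end{proof}

\subsection{The filling theorem}

\begin{theorem}\label{thm-filling}
Let $\cC\subset\cA_n$ be a curvature cone. Assume that either
\begin{enumerate}
\item $n=3$ and $T_3\in\cC$, or
\item $n=4$ and $\cC$ contains every $T$ with $T\leq0$ and $A(T)<0$.
\end{enumerate}
Then every Dehn filling of a finite-volume hyperbolic $n$-manifold with toral cusps admits a metric with $\Rm\in\cC$ that has constant curvature $-1$ on a nonempty open set. In particular, $S^n$ admits such a metric.
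\end{theorem}

\begin{proof}
We first verify the hypothesis of Lemma \ref{lem-torus}. For $n=3$ take $b=(1,2)$. Then $(k_{01},k_{02},k_{12})$ equals $(0,2,2)$ for $Q$ and $P(b)$, and $(1,3,3)$ for $P'$. Up to conjugation, these operators are $2T_3$ and $2T_3-I$.

For $n=4$ take $b=(1,\frac32,\frac{12}5)$. All the $k_{ij}$ are nonnegative, and one computes
\[
\begin{array}{c|c|c|c}
&(k_{01},k_{02},k_{03},k_{12},k_{13},k_{23})&\lambda(-\Ric)&-R\\ \hline
Q&(0,\ 1.5,\ 2.4,\ 1.5,\ 2.4,\ 0)&(3.9,\ 3.9,\ 3,\ 4.8)&15.6\\
P(b)&(0,\ 0.75,\ 3.36,\ 1.5,\ 2.4,\ 3.6)&(4.11,\ 3.9,\ 5.85,\ 9.36)&23.22\\
P'&(1,\ 2,\ 3.8,\ 2.5,\ 3.4,\ 3.9)&(6.8,\ 6.9,\ 8.4,\ 11.1)&33.2
\end{array}
\]
These values are exact. In each row every eigenvalue of $-\Ric$ exceeds $-R/6$, which means that $A<0$.

Now consider a cusp with lattice $L$ and primitive vector $\mu$ of length $\ell$. Choose linear coordinates $y$ on $\R^{n-1}$ in which $\mu=(2\pi,0,\dots,0)$ and the flat metric is $(\ell/2\pi)^2dy_1^2+dy_2^2+\dots+dy_{n-1}^2$. The metric of Lemma \ref{lem-torus} descends to $(0,\bar r]\times\R^{n-1}/L$, and by property (2) it attaches smoothly in place of the cusp.

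By property (1), its lift to $(0,\bar r]\times\R^{n-1}/\Z\mu$ extends smoothly to $D^2\times\R^{n-2}$. The group $L/\Z\mu\cong\Z^{n-2}$ acts there freely and isometrically, by rotations of $D^2$ combined with a lattice of translations of $\R^{n-2}$. The quotient is $D^2\times T^{n-2}$, and $\mu$ bounds a disc in it. We do this in every cusp and keep the hyperbolic metric elsewhere. The last assertion follows from Theorem \ref{thm-links}.
\end{proof}

\section{Deformations of Euclidean spaces}\label{sec-seed}

\begin{definition}
A \emph{seed} for a curvature cone $\cC\subset\cA_n$ is a smooth metric $h$ on $\R^n$ that equals $g_0$ outside a compact set, and satisfies $\Rm_h\in\overline{\cC}$ everywhere and $\Rm_h\in\cC$ at some point.
\end{definition}

After translating and rescaling, we can always assume that
\begin{equation}\label{normalized}
h=g_0\mbox{ outside }B_1,\qquad m(\Rm_h)\geq2m_0\mbox{ on }B_\sigma
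\end{equation}
for some $m_0>0$ and $0<\sigma<1$.

\subsection{From the sphere to Euclidean space}

\begin{proposition}\label{prop-neck}
Let $T_n\in\cC$. Suppose that $S^n$ has a metric with $\Rm\in\cC$ that has constant curvature $-1$ near a point $o$. Then $\cC$ has a seed.
\end{proposition}

\begin{proof}
Choose $\rho>0$ such that the ball of radius $2\rho$ about $o$ is isometric to a hyperbolic ball. On the punctured ball the metric is
\begin{equation}\label{cyl}
e^{2u(t)}(dt^2+g_{S^{n-1}}),\qquad u=-\log\sinh t,
\end{equation}
where the distance $d$ to $o$ is given by $\cosh d=\coth t$. For a general function $u$, put $q=u'$. By \eqref{conformal}, the metric in \eqref{cyl} has $e^{2u}\Rm=-B\wedge g$, where $B$ has the eigenvalues
\[
\lambda_1=q'+\tfrac12(1-q^2),\qquad\lambda_2=\dots=\lambda_n=\tfrac12(q^2-1).
\]
The hyperbolic metric has $q=-\coth t$ and $q'=q^2-1$.

Given $K>0$, choose a smooth positive function $F$ on $(-\infty,1)$ such that $F\geq\max\{q^2-1,K(1-q^2)\}$ and
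\[
F=q^2-1\ \mbox{ for }q\leq-\cosh\rho,\qquad F=(1-q)\log^2(1-q)\ \mbox{ near }q=1 .
\]
Keep the metric on $\{d\geq\rho\}$, and continue $q$ to larger $t$ by solving $q'=F(q)$. The solution reaches $1$ at a finite time $t_1$, and $1-q=e^{-1/(t_1-t)}$ just before that time. It therefore extends smoothly by $q=1$ for $t\geq t_1$.

Where $q\leq-1$ we have $\lambda_1\geq F/2>0$ and $\lambda_2\geq0$, so $\Rm\in\cC$. Where $|q|<1$ we have $\lambda_1\geq F$ and $|\lambda_2|\leq\lambda_1/(2K)$. Since $T_n\in\cC$ and $\cC$ is open, $\Rm\in\cC$ there as well if $K$ is large. For $t\geq t_1$ we have $u=t+c$, and the metric is Euclidean in the coordinates $x=e^{t+c}\omega$, $\omega\in S^{n-1}$.

The inverted coordinates $x/|x|^2$ form a smooth chart of $S^n$ at $o$, being a multiple of the Poincar\'e ball coordinates. By the disc theorem \cite{Palais}, a diffeomorphism of $S^n$ carries this chart, near $o$, to a stereographic one. Hence there is a diffeomorphism $S^n\setminus\{o\}\to\R^n$ that equals $x$ near $o$. It carries the new metric to a seed.
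\end{proof}

\subsection{Induction on the dimension}

\begin{proposition}\label{prop-induction}
If $\cC\subset\cA_n$ is a curvature cone containing $T_3$, then $\cC\cap\{\Ric<0\}$ has a seed.
\end{proposition}

\begin{proof}
For $3\leq k\leq n$, let
\[
\cC_k=\{T\in\cA_k:\ T\oplus0\in\cC,\ \Ric(T)<0\}.
\]
By \eqref{T3Tk}, this is a curvature cone containing $T_k$. Its closure is given by $T\oplus0\in\overline{\cC}$ and $\Ric(T)\leq0$. In particular,
\begin{equation}\label{product}
T\in\overline{\cC}_{k-1}\quad\Longrightarrow\quad T\oplus0\in\overline{\cC}_k .
\end{equation}
The cone $\cC_3$ has a seed by Theorem \ref{thm-filling} and Proposition \ref{prop-neck}. Let $k\geq4$, and let $h$ be a seed for $\cC_{k-1}$ satisfying \eqref{normalized}. We construct a seed for $\cC_k$.

\emph{Step 1. Enlarging the seed.} Let $\varphi=4-|y|^2$ on $\R^{k-1}$. It satisfies \eqref{phi-cond} on $B_2\setminus B_\sigma$ for some $a$. By Lemma \ref{lem-barrier}, $h_\delta=e^{2\delta\chi(\varphi)}h$ is a seed for all small $\delta$, and $\gamma=h_\delta-g_0$ is supported in $\overline{B}_2$. On $B_2\setminus B_1$ the metric $h_\delta$ is conformal to $g_0$, and with $\omega=\chi''(\varphi)$ we have
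\begin{equation}\label{tail}
\Rm_{h_\delta}+c\,\delta\omega I\in\overline{\cC}_{k-1},\qquad|\gamma|+|\partial\gamma|+|\partial^2\gamma|\leq C\delta\omega .
\end{equation}
The positive constants $c$ and $C$ do not depend on $\delta$.

\emph{Step 2. Two crossing cylinders.} Let $Y=(\R/2\pi\Z)^2\times\R^{k-2}$, with coordinates $(z_1,z_2,x)$ and $|z_i|\leq\pi$. Fix a unit vector $e\in\R^{k-2}$. Let $\gamma_1$ and $\gamma_2$ be the pullbacks of $\gamma$ by the maps
\[
p_1(z,x)=(z_2,x),\qquad p_2(z,x)=(z_1,x-3e).
\]
Put $U_i=p_i^{-1}(B_2)$ and $g=g_0+\gamma_1+\gamma_2$. Outside $U_1\cap U_2$, one of the $\gamma_i$ vanishes to infinite order, so $\Rm_g\in\overline{\cC}_k$ by \eqref{product}.

On the nonempty set $U_1\cap U_2$ we have $|x|>1$ and $|x-3e|>1$, so \eqref{tail} applies to both $\gamma_i$. Write $\omega_i=\omega\circ p_i$. In the orthonormal frame obtained by applying the matrix $g^{-1/2}$ to the coordinate frame, $\Rm_g$ is a smooth function of the $2$-jet of $g-g_0$, and this function vanishes at $0$. Therefore
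\[
\Rm_g=\Rm_{g_0+\gamma_1}+\Rm_{g_0+\gamma_2}+O(\delta^2\omega_1\omega_2).
\]
Let $J_i\in\cA_k$ be the extension by zero of $-I$ from the hyperplane orthogonal to $\partial_{z_i}$. By \eqref{product} and \eqref{tail}, $\Rm_{g_0+\gamma_i}-c\delta\omega_iJ_i\in\overline{\cC}_k$. Moreover $J_i\in\overline{\cC}_k$, $J_i\oplus0\in\cC$ and $\Ric(J_1+J_2)<0$, so $J_1+J_2\in\cC_k$. Writing $m=m_{\cC_k}$ and using that $\omega$ is bounded, we obtain
\[
m(\Rm_g)\geq\big(c\,\delta\,m(J_1+J_2)-C\delta^2\big)\min\{\omega_1,\omega_2\}>0
\]
for small $\delta$. Fix such a $\delta$. Then $g=g_0$ for $|x|\geq5$, $\Rm_g\in\overline{\cC}_k$ on $Y$, and $\Rm_g\in\cC_k$ on the open set $O=U_1\cap U_2$.

\emph{Step 3. Bending into $\R^k$.} Choose a smooth function $\phi$ on $Y$ that is positive on $\{|x|<6\}$, equals $36-|x|^2$ on a neighborhood of $\{|x|\geq6\}$, and has all its critical points in $O$. To obtain it, perturb $36-|x|^2$ to a Morse function, and move the finitely many critical points into $O$ by a compactly supported diffeomorphism of the connected set $\{|x|<6\}$. Let $O'\Subset O$ be a neighborhood of the critical points.

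For an integer $\rho\geq8$, lift $g$, $\phi$ and $O'$ to $(\R/2\pi\rho\Z)^2\times B_7$. Embed this manifold in $\R^k=\mathbb{C}^2\times\R^{k-4}$ by
\[
(z,x)\mapsto\big((\rho+x_1)e^{iz_1/\rho},\ (\rho+x_2)e^{iz_2/\rho},\ x_3,\dots,x_{k-2}\big).
\]
The Euclidean metric pulls back to $g_0+E_\rho$, where
\[
E_\rho=\sum_{j=1}^2\big((1+x_j/\rho)^2-1\big)dz_j^2,\qquad|E_\rho|_{C^2}\leq C/\rho .
\]
For large $\rho$, $g_\rho=g+E_\rho$ is a metric. It agrees with the Euclidean metric of $\R^k$ for $|x|\geq5$, so it extends to all of $\R^k$. We have $m(\Rm_{g_\rho})\geq-C/\rho$ on $\{|x|\leq5\}$, and $m(\Rm_{g_\rho})$ has a positive lower bound on $O'$ that is independent of $\rho$. Also, $\phi$ satisfies \eqref{phi-cond} on $\{|x|<6\}\setminus O'$, with $a$ independent of $\rho$.

Take $\chi$ from Lemma \ref{lem-barrier} for this $a$, and consider $e^{2\delta'\chi(\phi)}g_\rho$. First fix $\delta'>0$ so small that \eqref{barrier} applies and the curvature stays in $\cC_k$ on $O'$, for all large $\rho$. On $\{|x|\leq5\}\setminus O'$, the function $\chi''(\phi)$ has a positive lower bound, so \eqref{barrier} gives $\Rm\in\cC_k$ once $\rho$ is large. On $\{5\leq|x|<6\}$ the metric $g_\rho$ is flat, and \eqref{barrier} again gives $\Rm\in\cC_k$. Everywhere else the metric is Euclidean. Thus we have a seed for $\cC_k$.
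\end{proof}

\section{Proof of the main results}\label{sec-proof}

\subsection{From a seed to an arbitrary manifold}

\begin{proposition}\label{prop-global}
Suppose that $T_n\in\cC$ and that $\cC$ has a seed. There is $\Lambda=\Lambda(\cC)$ such that for every Riemannian $n$-manifold $(M,g)$ and every positive continuous function $\Theta$, there is a smooth metric $\tilde g$ with
\[
m(\Rm_{\tilde g})>\Theta,\qquad\Lambda^{-1}g\leq\tilde g\leq\Lambda g .
\]
\end{proposition}

\begin{proof}
Fix a seed $h$ satisfying \eqref{normalized}. Below, $C$ and $c_i$ denote positive constants depending only on $\cC$ and $h$, and $\eta>0$ is a small parameter.

\emph{Step 1. A scale function.} There is a positive continuous function $v_0\leq1$ on $M$ with the following property. For $0<s\leq v_0(p)$ and any orthonormal frame at $p$, the map $x\mapsto\exp_p(sx)$ embeds $B_{10}$, and the pullback of $s^{-2}g$ is $\eta$-close to $g_0$ in $C^2$. Choose a smooth function $v$ with
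\[
0<v\leq v_0,\qquad|dv|_g+|\nabla^2v|_g\leq\eta .
\]
One may take $v=\sum\epsilon_j\theta_j$, where $\{\theta_j\}$ is a locally finite partition of unity with compact supports and the $\epsilon_j>0$ are small. In this way $v$ can also be made smaller than any given positive continuous function.

Put $\hat g=v^{-2}g$ and $\xi_p(x)=\exp_p(v(p)x)$. Then
\begin{equation}\label{charts}
|\xi_p^*\hat g-g_0|_{C^2(B_{10})}+|\log v\circ\xi_p-\log v(p)|_{C^2(B_{10})}\leq C\eta .
\end{equation}
Let $\{p_i\}$ be a maximal set of points with mutual $\hat g$-distances at least $4$, and write $\xi_i=\xi_{p_i}$. For small $\eta$, \eqref{charts} shows that the sets $\xi_i(B_{3/2})$ are disjoint and that the sets $\xi_i(B_5)$ cover $M$. By counting separated points in a chart $\xi_p$, each set $\xi_p(B_1)$ meets at most $C$ of the sets $\xi_i(B_6)$.

\emph{Step 2. Inserting the seeds.} Define
\[
g_1=\hat g+\sum_i(\xi_i)_*(h-g_0).
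\]
On $B_{3/2}$, the tensor $\xi_i^*g_1$ is $C\eta$-close to $h$ in $C^2$. Outside the sets $\xi_i(B_1)$ we have $g_1=\hat g$. So for small $\eta$, $g_1$ is a metric with $C^{-1}\hat g\leq g_1\leq C\hat g$, and the difference of the Levi-Civita connections of $g_1$ and $\hat g$ is bounded by $C$. With $Z=\bigcup_i\xi_i(B_\sigma)$,
\begin{equation}\label{g1}
m(\Rm_{g_1})\geq-C\eta\ \mbox{ on }M,\qquad m(\Rm_{g_1})\geq m_0\ \mbox{ on }Z .
\end{equation}
For the rest of the proof, norms and derivatives refer to $g_1$. By \eqref{charts},
\[
|d\log v|+|\nabla^2\log v|\leq C\eta .
\]

\emph{Step 3. Spreading the curvature.} Let $\varphi_i=36-|x|^2$ in the chart $\xi_i$. It satisfies \eqref{phi-cond} on $\xi_i(B_6\setminus B_\sigma)$, with $a$ depending only on $h$ and $\sigma$. Take $\chi$ from Lemma \ref{lem-barrier}, extend each $\chi(\varphi_i)$ by zero, and put $w=\sum_i\chi(\varphi_i)$. This function is smooth, and $|w|+|dw|+|\nabla^2w|\leq C$.

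At a point outside $Z$, every summand satisfies $m(-\nabla^2\chi(\varphi_i)\wedge g_1)\geq0$ by \eqref{barrier-lin}, and at least one has $\varphi_i\geq11$. Superadditivity of $m$ gives
\begin{equation}\label{spread}
m(-\nabla^2w\wedge g_1)\geq c_1\quad\mbox{on }M\setminus Z .
\end{equation}
Let $u=\delta w+\log v$ and $\tilde g=e^{2u}g_1$. By \eqref{conformal}, \eqref{g1} and \eqref{spread},
\[
m(e^{2u}\Rm_{\tilde g})\geq
\begin{cases}
c_1\delta-C\delta^2-C\eta&\mbox{on }M\setminus Z,\\
m_0-C\delta-C\eta&\mbox{on }Z .
\end{cases}
\]
Fix $\delta$ small, and then $\eta$ small. We obtain $m(\Rm_{\tilde g})\geq c_2v^{-2}$, which exceeds $\Theta$ if $v$ was chosen small enough. Finally, $\tilde g=e^{2\delta w}v^2g_1$ is uniformly equivalent to $v^2\hat g=g$.
\end{proof}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-sec}}

The cone $\cC\cap\{\Ric<0\}$ contains $T_n$ by \eqref{T3Tk}, and it has a seed by Proposition \ref{prop-induction}. Apply Proposition \ref{prop-global} to it. For this cone, $\Ric(T)\leq-(n-1)m(T)$, so \eqref{main-concl} follows. This proves Theorem \ref{thm-main}.

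The set
\[
\cC_\varepsilon=\{T\in\cA_n:\ T<-\varepsilon R(T)I\}
\]
is open, convex and invariant. Taking traces shows that $R<0$ on it, and it contains $T_3$. Theorem \ref{thm-sec} follows by applying Theorem \ref{thm-main} to $\cC_\varepsilon$ and any complete metric $g$. \qed

\subsection{Proof of Theorem \ref{thm-low}}

Theorem \ref{thm-filling} and Proposition \ref{prop-neck} give the following statement.
\begin{equation}\label{seed4}
\begin{minipage}{0.82\textwidth}
A curvature cone in $\cA_4$ has a seed if it contains $T_4$ and every $T$ with $T\leq0$ and $A(T)<0$.
\end{minipage}
\end{equation}
Consider the cone $\cC_\varepsilon\cap\{\Ric<0\}\cap\{A<-\varepsilon R\,g\}$. It contains $T_n$, since $A(T_n)=-e_1\otimes e_1$. For $n=3$ we apply Theorem \ref{thm-main}. For $n=4$ we apply \eqref{seed4} and Proposition \ref{prop-global}, noting that $A<0$ implies $\Ric<0$. The assertion about $S^4$ is Theorem \ref{thm-filling} for the cone $\{A<0\}$. \qed

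\subsection{Proof of Theorem \ref{thm-3d}}

If $T_3\in\cC$, then (1) holds by Theorem \ref{thm-main}, and (2) fails. Suppose that some $T\in\cC$ has sectional curvature $\kappa\geq0$ on the plane $e_2\wedge e_3$. Average $T$ over the stabilizer $O(2)$ of $e_1$. The result lies in $\cC$, and it has the eigenvalue $\kappa$ on $e_2\wedge e_3$ and a double eigenvalue $\kappa'$ on $e_1\wedge e_2$, $e_1\wedge e_3$. Since $R<0$, we have $\kappa'<0$. Adding $-\kappa I$ shows that $(\kappa-\kappa')T_3\in\cC$.

Hence, if $T_3\notin\cC$, all elements of $\cC$ have negative sectional curvature. A closed orientable $3$-manifold of negative sectional curvature is aspherical and has no $\Z^2$ in its fundamental group, so it is hyperbolic by the geometrization theorem \cite{MT}. The converse holds because $-I\in\cC$. \qed

\section{Complete metrics with prescribed curvature}\label{sec-prescribed}

\subsection{Proof of Theorem \ref{thm-prescribed}}

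The set $\cC=\{T:\lambda(-A(T))\in\Gamma\}$ is a curvature cone. It contains $T_n$ if and only if $\Gamma$ is of type 2. Since $\lambda(-\Ric(T_3))=(2,1,1,0,\dots,0)$, the vector $\lambda(-A(T_3))$ is a positive multiple of $\lambda^*$.

Under the hypotheses of the theorem, therefore, $T_n\in\cC$ and $\cC$ has a seed. This follows from \eqref{T3Tk} and Proposition \ref{prop-induction} if $n\neq4$, and from \eqref{seed4} if $n=4$. In particular $\Gamma$ is of type 2 in all cases.

By the definition of $m$, we have $\lambda(-A(T))-\frac12m(T)\one\in\overline\Gamma$. Concavity and homogeneity then give
\[
f(\lambda(-A(T)))\geq\tfrac12m(T)f(\one)\qquad\mbox{for }T\in\cC .
\]
So Proposition \ref{prop-global} provides a complete metric $g$ on $M$ with
\begin{equation}\label{subsolution}
\lambda(-g^{-1}A_g)\in\Gamma,\qquad f(\lambda(-g^{-1}A_g))\geq\psi .
\end{equation}

Next we put \eqref{main-equ} in the form \eqref{equ-tau}. Let $P_s\lambda=\lambda+s\sigma_1(\lambda)\one$. As $\Gamma$ is open and of type 2, we can choose $s>0$ so small that $\Gamma'=P_s\Gamma$ contains the coordinate vectors $e_i$. Then $\Gamma_n\subset\Gamma'\subset\Gamma_1$. The function $\tilde f=f\circ P_s^{-1}$ satisfies \eqref{structure} on $\Gamma'$, because concavity and homogeneity imply $\partial\tilde f/\partial\lambda_i\geq\tilde f(e_i)>0$. For $\tau=1-(n-2)s$ we have
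\[
\lambda(-g^{-1}A^\tau_g)=P_s\lambda(-g^{-1}A_g).
\]
Hence \eqref{main-equ} is equation \eqref{equ-tau} for $(\tilde f,\Gamma')$. If $M$ is noncompact, \eqref{subsolution} and Theorem \ref{thm-yuan} give a complete solution conformal to $g$.

If $M$ is closed, we use the continuity method as in \cite{GV}, for
\[
f(\lambda(-g^{-1}A_{e^{2u}g}))=\psi_te^{2u},\qquad\psi_t=(1-t)f(\lambda(-g^{-1}A_g))+t\psi .
\]
At $t=0$ the solution is $u=0$. The linearized operator is elliptic with negative zero order coefficient, so it is invertible. Evaluating the equation at the maximum and minimum points of $u$ bounds $|u|$. Theorem \ref{thm-yuan} then bounds $|u|_{C^2}$, and the Evans-Krylov and Schauder estimates give the higher order bounds. So there is a solution at $t=1$.

Finally, if $n=3$ and $\Gamma$ is not of type 2, then $T_3\notin\cC$. By Theorem \ref{thm-3d}, $S^3$ has no metric with $\lambda(-g^{-1}A_g)\in\Gamma$. \qed

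\subsection{Application to the Einstein tensor}

With $\lambda=\lambda(-g^{-1}A_g)$, the eigenvalues of $G_g$ are $\mu_i(\lambda)=(n-2)(\sigma_1(\lambda)-\lambda_i)$. The pair
\[
f=\sigma_k^{1/k}\circ\mu,\qquad\Gamma=\mu^{-1}(\Gamma_k)
\]
satisfies \eqref{structure}. The vector $\mu(\lambda^*)$ is a positive multiple of $(0,1,1,2,\dots,2)$, which lies in $\Gamma_k$ for $k\leq n-1$. Thus $\lambda^*\in\Gamma$. Averaging the last $n-1$ entries of $\lambda^*$ shows that $\Gamma$ is of type 2. So Corollary \ref{coro-einstein} follows from Theorem \ref{thm-prescribed}. For $k=n=3$, admissibility means $G_g>0$, which is the same as $\Sec_g<0$, and this is impossible on $S^3$.

\subsection{Application to the modified Schouten tensors}

For $\tau<1$, let $s=(1-\tau)/(n-2)$, $f=\sigma_n^{1/n}\circ P_s$ and $\Gamma=P_s^{-1}\Gamma_n$. This pair satisfies \eqref{structure}, and $\Gamma$ is of type 2. Theorem \ref{thm-prescribed} gives the existence part of Corollary \ref{coro-tau}.

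For $\tau=1$, the torus $T^n$ has no metric with $A_g<0$. If $n=3$, such a metric would have negative sectional curvature. If $n=4$, it would contradict the Chern-Gauss-Bonnet formula
\[
0=8\pi^2\chi(T^4)=\int_{T^4}\Big(\frac14|W_g|^2+4\sigma_2(g^{-1}A_g)\Big)dv_g,
\]
in which $W_g$ is the Weyl tensor.

\end{document}
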